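\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Normal Numbers of Small Discrepancy Without Backtracking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\maketitle
\begin{abstract}
We consider how evenly the fractional parts of $\xi, b\xi, b^2\xi, \ldots$ can be distributed, a problem raised by Korobov in 1955. In 1999 Levin found a number $\xi$ for which the first $N$ of them have discrepancy $O((\log N)^2/N)$, and it has been an open question whether this order can be lowered. We show that it can. For every base $b \geq 2$ there are a constant $c > 0$ and a computable number $\xi$ with discrepancy $O((\log N)^{2-c}/N)$. The digits of $\xi$ are generated by composing uniform morphisms over a large alphabet, and these morphisms are selected one at a time by a greedy algorithm that never backtracks.
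\end{abstract}

\section{Introduction}

One of the oldest links between words and number theory is the notion of normality. Fix an integer $b \geq 2$. A real number $\xi$ is \emph{normal} in base $b$ if every word of length $k$ over $\{0, \ldots, b-1\}$ occurs in the base-$b$ expansion of $\xi$ with limiting frequency $b^{-k}$. Champernowne's number $0.123456789101112\cdots$ is an example in base 10. An equivalent condition is that the \emph{discrepancy}
\[D_N(\xi) = \sup_{0 \leq \gamma \leq 1} \left| \frac{\#\{0 \leq t < N : \{b^t \xi\} < \gamma\}}{N} - \gamma \right|\]
tends to 0; see \cite{Bugeaud} for background. For almost all $\xi$ the convergence is no faster than $N^{-1/2}$. On the other hand, by a theorem of Schmidt \cite{Schmidt} that applies to all sequences in $[0,1)$, the quantity $N D_N(\xi)$ always exceeds a constant multiple of $\log N$ infinitely often.

Korobov \cite{Korobov} asked how quickly $D_N(\xi)$ can decay. The best answer known to us is that of Levin \cite{Levin}, who used Pascal's triangle modulo 2 to construct a number with $N D_N(\xi) = O((\log N)^2)$. Becher and Carton \cite{BC} recast his construction in terms of nested perfect necklaces, and obtained many more numbers with the same bound. Hofer and Larcher \cite{HL1,HL2} proved that in prime bases the order $(\log N)^2$ is exact for Levin's number. As they point out, this could be taken as evidence that no normal number does better, and they leave the question open.

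Our approach resembles work of Guay-Paquet and Shallit \cite{GPS} on a different subject. A greedy attempt to avoid squares over three letters soon runs out of choices. They observed that backtracking disappears once the alphabet is enlarged, and they described the resulting overlap-free word by a sequence of morphisms, each defined in terms of the earlier ones. Levin's word can also be built from a sequence of morphisms, as we explain in Sections~\ref{morphisms} and~\ref{warmup}, and over two letters there is no choice at all at any step. We therefore group the digits into letters of a much larger alphabet. There are then many ways to continue at each step, and a greedy algorithm can pick one that never has to be revised. The outcome is a number with
\[N D_N(\xi) = O\big((\log N)^{2-c}\big)\]
for some $c = c(b) > 0$, so Levin's order is not the best possible. The constant $c$ that we obtain is small, and we do not determine the optimal order.

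The source of the gain is as follows. Levin's word is cut into blocks of about $\log N$ digits, which are arranged in about $\log N$ nested levels, and each level costs $O(1)$ for each position in a block. Using letters of $R$ digits divides the number of levels by $R$. The difficulty is to keep the cost of a level from growing, although each level is now divided into $b^R$ parts. This requires an arithmetic result with no counterpart in \cite{GPS}, which is proved in Section~\ref{multipliers}. The greedy algorithm and the main result are in Section~\ref{greedy}.

\section{Notation}

The base $b$ is fixed throughout. Constants implied by $O(\cdot)$ and $\ll$ depend only on $b$, as does the constant $C$, which may change from line to line.

We write $e(x) = e^{2\pi i x}$, and $\|x\|$ for the distance from $x$ to the nearest integer. The number of divisors of $n$ is $\tau(n)$, the M\"obius function is $\mu$, and $\one[\,\cdot\,]$ is 1 or 0 according as the condition in brackets holds or not.

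Given $R \geq 1$, we put $Q = b^R$ and $\Z_Q = \Z/Q\Z$. An element of $\Z_Q$ is called a \emph{letter}. We identify it with an integer in $[0,Q)$, and hence with a word of $R$ \emph{digits} in base $b$, most significant first. An \emph{arc} is a possibly empty set of consecutive residues.

Let $K \geq 1$, and let $p \geq 2K$ be a power of 2. A \emph{block} is a word $y = y[0] \cdots y[p-1]$ of $p$ letters. Blocks are added and multiplied by scalars letter by letter, and their indices are read modulo $p$. We write $y[i \ldots i']$ for $y[i] \cdots y[i']$.

For $l, t \in \N$, let $\pi_l[t] \in \{0,1\}$ be the remainder of $\binom{t}{l}$ modulo 2. For $l < p$ this has period $p$ in $t$, so we can regard $\pi_l$ as a block. We have $\pi_l[t] = 0$ for $t < l$ and $\pi_l[l] = 1$, and for $\epsilon \in \{0,1\}$,
\begin{equation}\label{lucas}
\pi_{2l}[2t+\epsilon] = \pi_l[t], \qquad \pi_{2l+1}[2t+\epsilon] = \epsilon\, \pi_l[t].
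\end{equation}

\section{Words generated by a sequence of morphisms}
\label{morphisms}

In this section we describe a family of finite words that contains Levin's, and we express their discrepancy as a sum of $K$ terms. The $j$th term will depend only on the first $j$ choices made, which is what allows us to proceed greedily.

\begin{definition}
A sequence of blocks $v_0, \ldots, v_{j-1}$ with $0 \leq j \leq K$ is a \emph{Pascal list} if for each $l < j$ we have $v_l \equiv \pi_l \pmod b$ and $v_l[t] = 0$ for $0 \leq t < l$. We let $V_j$ denote the set of its linear combinations over $\Z_Q$.
\end{definition}

The following property of Pascal's triangle is the basis of Levin's construction.

\begin{lemma}\label{window}
Given a Pascal list of length $j$ and a position $i$, every word of $j$ letters equals $y[i \ldots i+j-1]$ for exactly one linear combination $y$ of the list.
\end{lemma}

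\begin{proof}
We must show that a certain $j \times j$ determinant is a unit, and this can be checked modulo $b$. So suppose that $f = \sum_{l<j} c_l \pi_l$ vanishes modulo $b$ at $j$ consecutive positions. We show by induction on $j$ that all the $c_l$ vanish modulo $b$. This is clear for $j \leq 1$. Put $c_j = 0$. By \eqref{lucas},
\[f[2t] = \sum_{l < j/2} c_{2l}\, \pi_l[t], \qquad f[2t+1] = \sum_{l < j/2} (c_{2l} + c_{2l+1})\, \pi_l[t].\]
If $j$ is even, each sum has $j/2$ terms and $j/2$ consecutive zeros, and we are done. If $j = 2r+1 \geq 3$, one of the sums has $r+1$ consecutive zeros, so its coefficients vanish. In particular $c_{2r}$ vanishes, and the other sum is left with $r$ terms and $r$ consecutive zeros.
\end{proof}

For a block $y$ and a position $i$, let $y'$ be the element of $V_j$ that agrees with $y$ at positions $i, \ldots, i+j-1$, and set
\[(\partial_j y)[i] = y[i+j] - y'[i+j].\]
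Then $\partial_j$ is a linear map on blocks, with kernel $V_j$. The letter $(\partial_j y)[i]$ is a linear form in $y[i], \ldots, y[i+j]$ in which $y[i+j]$ has coefficient 1. If $j \geq 1$, then the coefficient of $y[i]$ is a unit, since up to sign it is the determinant of the bijection $y[i \ldots i+j-1] \mapsto y[i+1 \ldots i+j]$ given by $y \in V_j$.

If $v_j$ extends the list, we call the letters of $\partial_j v_j$ its \emph{multipliers}. They are units, by Lemma~\ref{window} for the extended list, and they are congruent modulo $b$ to the letters of $\partial_j \pi_j$.

Now let $v_0, \ldots, v_{K-1}$ be a Pascal list of full length. Treating each block as a single symbol, define morphisms $\varphi_0, \ldots, \varphi_{K-1}$ by
\[\varphi_j(y) = y \cdot (y + v_j) \cdot (y + 2v_j) \cdots (y + (Q-1)v_j),\]
where the dots denote concatenation. Applying them to the zero block gives
\[\varphi_0 \circ \varphi_1 \circ \cdots \circ \varphi_{K-1}(0) = B_0 B_1 \cdots B_{Q^K-1},\]
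where $B_n = \sum_j n_j v_j$ for $n = \sum_j n_j Q^j$ with $0 \leq n_j < Q$. The \emph{word of the list} is this word written out as $pRQ^K$ digits. Note that
\[B_{n+1} = B_n + v_0 + \cdots + v_\nu,\]
where $\nu$ is the least index with $n_\nu \neq Q-1$. Thus the increments are dictated by the ruler sequence in base $Q$.

We need to read past the end of a block, and to do so before the list is complete. For any block $y$ and $t < K$, there are unique letters $d_0, \ldots, d_t$ such that $y$ agrees with $\sum_{l \leq t} d_l v_l$ at positions $0, \ldots, t$, and $d_l$ depends only on $y[0 \ldots l]$ and $v_0, \ldots, v_l$. Define a word $\hat y$, with indices not reduced modulo $p$, by $\hat y[i] = y[i]$ for $0 \leq i < p$ and
\[\hat y[p+t] = y[t] + \sum_{l=0}^{t} \one[d_0 = \cdots = d_{l-1} = Q-1]\, v_l[t] \qquad (0 \leq t < K).\]
Then $\hat B_n$ is a prefix of $B_n B_{n+1}$ for $n < Q^K - 1$. We will make repeated use of the following property:
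\begin{equation}\label{carry}
\hat y[p+t] - y[t] \text{ depends only on } y[0 \ldots t-1] \text{ and } v_0, \ldots, v_t.
\end{equation}
In particular, for $0 \leq i < p$ and $j \leq K$, the words $\hat y[i+1 \ldots i+j]$ and $y[i+1 \ldots i+j]$ determine each other once $v_0, \ldots, v_{j-1}$ are known.

A \emph{place} is a pair $(i,s)$ with $0 \leq i < p$ and $0 \leq s < R$; it refers to the digit of letter $i$ that is preceded by $s$ other digits of that letter. For a given place, put $q = b^{R-s}$, and let $w_j(y) \in [0, Q^j)$ be the integer formed by the $jR$ digits of $\hat y$ that begin there. Thus $w_0(y) = 0$, and for $j \geq 1$ the digits of $w_j(y)$ are those of
\[\hat y[i] \bmod q, \quad \hat y[i+1], \quad \ldots, \quad \hat y[i+j-1], \quad \lfloor \hat y[i+j]/q \rfloor.\]
The function $w_j$ depends only on $v_0, \ldots, v_{j-1}$.

\begin{lemma}\label{once}
For every place and $0 \leq j \leq K$, the function $w_j$ takes each value in $[0,Q^j)$ exactly once on each coset of $V_j$.
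\end{lemma}

\begin{proof}
Let $j \geq 1$. On a coset, $\partial_j y$ is constant, and $y[i \ldots i+j-1]$ takes every value once. Prescribe $\hat y[i] \bmod q$ and $\hat y[i+1 \ldots i+j-1]$. This leaves $b^s$ blocks, for which $y[i]$ runs through a residue class modulo $q$. By \eqref{carry} and the form of $\partial_j$, the letter $\hat y[i+j]$ is a constant plus a unit multiple of $y[i]$. So it also runs through a residue class modulo $q$, and $\lfloor \hat y[i+j]/q \rfloor$ takes each value once.
\end{proof}

\begin{definition}
A \emph{test} is a triple $\sigma = (x, n, \Gamma)$, where $x$ is a block and $n, \Gamma$ are integers in $[0,Q^K)$. Write $n = \sum_j n_j Q^j$ as above, and put $\Gamma_j = \lfloor \Gamma/Q^{K-j} \rfloor$. For $0 \leq j < K$, let $Y_j$ be the union of the cosets $x - m v_j + V_j$ for $1 \leq m \leq n_j$. The \emph{error at level $j$} is
\[E_j(\sigma) = \sum_{\text{places}} \Big( \#\{y \in Y_j : w_{j+1}(y) < \Gamma_{j+1}\} - n_j \Gamma_{j+1}/Q \Big).\]
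\end{definition}

There are $Q^{p+2K}$ tests, and $E_j(\sigma)$ depends only on $\sigma$ and $v_0, \ldots, v_j$.

\begin{lemma}\label{errors}
Let $W$ be the word of a Pascal list of length $K$, and suppose the base-$b$ expansion of $\xi \in [0,1)$ begins with $W$. Then for $1 \leq N \leq |W|$,
\[N D_N(\xi) \leq \max_\sigma \sum_{j<K} |E_j(\sigma)| + O(KpR).\]
\end{lemma}

\begin{proof}
Let $0 \leq \gamma < 1$. At a cost of $pR$, we may replace $N$ by $npR$ with $0 \leq n < Q^K$. Take $\sigma = (B_n, n, \lfloor Q^K \gamma \rfloor)$. The set $\{B_0, \ldots, B_{n-1}\}$ is the disjoint union of $Y_0, \ldots, Y_{K-1}$.

Fix $j$ and a place. The number $\{b^t\xi\}$ whose digits begin at that place of a block $y \in Y_j$ is less than $\gamma$ if $w_{j+1}(y) < \Gamma_{j+1}$, and greater than $\gamma$ if $w_{j+1}(y) > \Gamma_{j+1}$. Since $Y_j \subseteq B_n + V_{j+1}$, Lemma~\ref{once} shows that $w_{j+1}(y) = \Gamma_{j+1}$ for at most one $y$. Also $|Y_j|\gamma = n_j Q^j \gamma$ differs from $n_j \Gamma_{j+1}/Q$ by at most 1. Summing over the $K$ levels and the $pR$ places gives the result.
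\end{proof}

\section{Levin's bound}
\label{warmup}

Before enlarging the alphabet, let us see what single digits give. Take $R = 1$, $p = 2K$ with $K$ a power of 2, and $v_j = \pi_j$. By Lemma~\ref{once}, the number of blocks with $w_{j+1}(y) < \Gamma_{j+1}$ in a coset of $V_j$ is $\Gamma_j$ or $\Gamma_j + 1$, and this is within 1 of $\Gamma_{j+1}/Q$. Hence $|E_j(\sigma)| \leq pb$, and the bound in Lemma~\ref{errors} is $O(K^2)$. Concatenating the words for $K = 1, 2, 4, \ldots$ gives a number with $N D_N(\xi) = O((\log N)^2)$. This is essentially Levin's construction and proof.

When $Q = 2$ every multiplier must be 1, and there is only one Pascal list. For larger $Q$ there are many lists, but the argument just given only yields $|E_j(\sigma)| \leq pRQ$. We will see that a suitable list makes the factor $Q$ disappear on average over $j$, even when $R$ is a small power of $K$.

\section{Multipliers over a large alphabet}
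\label{multipliers}

The error at a level will be expressed in terms of the distribution of the multiples of its multipliers. By a \emph{progression} we mean a set $P = \{m_0 + qm : 0 \leq m < n\}$ of integers, where $q \mid Q$ and $0 \leq n \leq Q/q$. For a unit $a$ of $\Z_Q$, a progression $P$ and an arc $J$ of $\Z_Q$, let
\[\Delta(a; P, J) = \#\{m \in P : am \in J\} - |P|\,|J|/Q.\]

\begin{theorem}\label{good}
There is an integer $C_1 \geq 1$, depending only on $b$, with the following property. For all sufficiently large $R$ there is a set $\G$ of units of $\Z_Q$ such that, for every $u$ coprime to $b$, every progression $P$ and every arc $J$,
\begin{enumerate}[(a)]
	\item the proportion of the letters $a \equiv u \pmod b$ that lie outside $\G$ is at most $1/(2R)$;
	\item $|\Delta(a; P, J)| \leq R^{C_1}$ for all $a \in \G$;
	\item the average of $\Delta(a; P, J)$ over the $a \in \G$ with $a \equiv u \pmod b$ is $O(1)$.
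\end{enumerate}
\end{theorem}

Statements like (a) and (b) are familiar from the theory of good lattice points \cite{Niederreiter}, and Levin \cite{Levin} used such multipliers in a second construction, which gives the order $(\log N)^3$. The main point is (c). The letters that we discard are rare, but their values of $\Delta$ are large, and we have to show that these values cancel.

For the rest of this section, $R \geq 2$ and $u$ is fixed. Probabilities and expectations refer to a uniformly random letter $a \equiv u \pmod b$. Note that $\tau(Q) \leq R^C$.

Let $\F$ be the set of reduced fractions $\rho = g/h$ with $1 \leq h \leq Q$ and $1 \leq |g| \leq Q$. We measure how well $\rho$ approximates $a$ by
\[\lambda(a, \rho) = \frac{\gcd(ah - g, Q)}{|hg|}.\]
The set $\G$ will consist of the units that have no very good approximation.

\begin{lemma}\label{count}
Let $t \geq 1$.
\begin{enumerate}[(a)]
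	\item For every $a$, the sum of $\lambda(a,\rho)$ over the $\rho \in \F$ with $\lambda(a,\rho) \leq t$ is $O(R^C t)$.
	\item The probability that $\lambda(a,\rho) > t$ for some $\rho \in \F$ is $O(R^C/t)$.
	\item The expected number of pairs of distinct $\rho, \rho' \in \F$ with $\lambda(a,\rho) > t$ and $\lambda(a,\rho') > t$ is $O(R^C t^{-5/3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $t > 0$, if $\lambda(a, g/h) > t$, then there is a divisor $z$ of $Q$ with $z \mid ah - g$ and $|hg| < z/t$. So there is a power of two $H \leq 2Q$ with
\begin{equation}\label{box}
h \leq H, \qquad |g| \leq G := \frac{2z}{tH}, \qquad z \mid ah - g.
\end{equation}
There are $O(R^C)$ choices of $(z,H)$. Also, $z \mid ah - g$ forces $\gcd(h,z) = 1$, so it determines $a$ modulo $z$ and has probability at most $b/z$.

(a) For fixed $a$, $z$ and $H$, the solutions $(h,g)$ of \eqref{box} are points of a lattice of determinant $z$. They have distinct slopes and lie in a rectangle of area $4z/t$. Two points with consecutive slopes form, with the origin, a triangle of area at least $z/2$, and these triangles have disjoint interiors. So there are at most $1 + 8/t$ solutions. Hence, for every $t > 0$, there are $O(R^C(1 + 1/t))$ fractions with $\lambda(a,\rho) > t$. Since $\lambda(a,\rho) \geq Q^{-2}$, the claim follows by summing over dyadic ranges of $\lambda$.

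(b) For each $(z,H)$, at most $4z/t$ fractions satisfy the inequalities in \eqref{box}, and each satisfies the congruence with probability at most $b/z$.

(c) Fix $(z,H)$ for $\rho = g/h$ and $(z',H')$ for $\rho' = g'/h'$, with $G, G' \geq 1$, and let $d = \gcd(z,z')$. The two congruences hold together with probability at most $b/\lcm(z,z')$, and they can only do so if
\begin{equation}\label{det}
hg' - h'g = \ell d
\end{equation}
for some integer $\ell$, which is nonzero because $\rho \neq \rho'$. By symmetry, assume that $X := H'G \geq HG'$. Then $|\ell| \leq L := 2X/d$, and we may assume $L \geq 1$. Put
\[V = HG'L = 8 \lcm(z,z')/t^2.\]
It is enough to show that \eqref{det} has $O(R^C V t^{1/3})$ solutions. We have $X \leq HGH'G' = 4zz'/t^2 \leq V^2 t^2$, so the number $Z = \max(H, G', L)$ satisfies
\begin{equation}\label{longest}
Z \geq V^{1/3} \geq X^{1/6} t^{-1/3}.
\end{equation}

Given $(h, g', \ell)$, there are at most $\tau(|hg' - \ell d|)$ choices of $(h', g)$, and there are none unless $1 \leq |hg' - \ell d| \leq X$. We use an inequality of the kind due to van der Corput and Landreau \cite{Landreau}: for $1 \leq n \leq X$,
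\[\tau(n) \leq 2^6 \sum_{\delta \mid n,\ \delta \leq X^{1/7}} \tau(\delta)^{13}.\]
Indeed, $n$ has at most 6 prime factors exceeding $X^{1/7}$, counted with multiplicity. The others can be merged into factors that are at most $X^{1/7}$, any two of which have product exceeding $X^{1/7}$. There are at most 13 such factors, and $\tau$ is submultiplicative.

For each $\delta$, we count the triples $(h, g', \ell)$ with $\delta \mid hg' - \ell d$ by solving for the variable with the longest range. If this is $\ell$, there are $O(L \gcd(d,\delta)/\delta + 1)$ solutions for each $(h,g')$. If it is $h$, there are $O(H \gcd(g',\delta)/\delta + 1)$ solutions for each $(g',\ell)$, and $\sum_{g'} \gcd(g',\delta) \leq 2G'\tau(\delta)$. The case of $g'$ is the same. So the number of triples is
\[\ll V \left( \frac{\tau(\delta) \gcd(d,\delta)}{\delta} + \frac{1}{Z} \right).\]
Since $\log X \ll R$, we have the standard estimate $\sum_{\delta \leq X} \tau(\delta)^{14}/\delta \ll R^C$. Sorting $\delta$ by $\gcd(d,\delta)$ shows that inserting this factor only changes $C$, because $d \mid Q$. The number of solutions of \eqref{det} is therefore $O(R^C V (1 + X^{1/7}/Z))$, and \eqref{longest} completes the proof.
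\end{proof}

The cancellation in Theorem~\ref{good}(c) comes from the next lemma. Bounds of this kind go back to Telyakovskii \cite{Telyakovskii}; we include the short proof.

\begin{lemma}\label{cross}
There is an absolute bound for
\[\Bigg| \sum_{\substack{0 < |h| \leq H,\ 0 < |g| \leq G \\ |hg| \geq M}} \frac{e(hx + gy)}{hg} \Bigg|\]
that holds for all real $x$, $y$, $H$, $G$ and $M$.
\end{lemma}

\begin{proof}
Let $s_G(y) = \sum_{1 \leq g \leq G} \sin(2\pi g y)/g$. These sums are uniformly bounded. The sum over the whole rectangle is $-4 s_H(x) s_G(y)$, so it suffices to bound
\[\sum_{1 \leq h \leq H} \frac{\sin(2\pi h x)}{h}\, s_{\min(G, M/h)}(y)\]
for $G, M \geq 1$ and $\|y\| \neq 0$. The terms with $h \leq M/G$ give a product of two bounded sums. For the others, use the bounds $s_U(y) \ll U\|y\|$ and $s_\infty(y) - s_U(y) \ll 1/(U\|y\|)$. With $\kappa = M\|y\|$, they give
\[s_{M/h}(y) = s_\infty(y) \one[h \leq \kappa] + O(\min(\kappa/h, h/\kappa)).\]
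The first term leads to a sum of $\sin(2\pi hx)/h$ over an interval, which is bounded. The second contributes $O(\sum_h h^{-1} \min(\kappa/h, h/\kappa)) = O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{good}]
Let the integer $C_0 \geq 1$ be a valid exponent in all three parts of Lemma~\ref{count}, and put $U = R^{C_0+2}$. Let $\G$ be the set of units $a$ with $\lambda(a,\rho) \leq U^4$ for all $\rho \in \F$. Part (a) follows from Lemma~\ref{count}(b) when $R$ is large.

Next we expand $\Delta$ in a Fourier series. Let $P = \{m_0 + qm : 0 \leq m < n\}$ and $r = Q/q$, and put
\[c(h) = \frac{1}{Q} \sum_{k \in J} e(-hk/Q), \qquad S(g) = \sum_{0 \leq m < n} e(gm/r).\]
Then
\[\#\{m \in P : am \in J\} = \sum_{h \bmod Q} c(h)\, e(ahm_0/Q)\, S(ah).\]
The terms with $r \mid h$ add up to $n\,|J \cap (am_0 + q\Z_Q)|/r = n|J|/Q + O(1)$. For the other terms, we choose representatives with $|h| \leq Q/2$ and $g \equiv ah \pmod r$ with $|g| \leq r/2$, giving weight $1/2$ to each endpoint of these two ranges. This gives
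\begin{equation}\label{fourier}
\Delta(a; P, J) = O(1) + \sum_{\substack{h, g \neq 0 \\ r \mid ah - g}} W(h,g)\, e(ahm_0/Q),
\end{equation}
where $W(h,g)$ is $c(h) S(g)$ times the endpoint weights, and is 0 outside the two ranges.

Summing the geometric series shows that, for suitable real $x_1, x_2, y_1, y_2$,
\[c(h) S(g) = \frac{e(hx_1) - e(hx_2)}{2iQ \sin(\pi h/Q)} \cdot \frac{e(gy_1) - e(gy_2)}{2i \sin(\pi g/r)}.\]
The function $\theta/\sin\theta$ is even, and is monotone and bounded on $(0, \pi/2]$. So by partial summation in $|h|$ and in $|g|$, the function $W$ is a linear combination of functions of the form
\begin{equation}\label{basic}
\one\big[|h| \leq H,\ |g| \leq G\big]\, \frac{e(hx + gy)}{hg},
\end{equation}
with coefficients whose absolute values add up to $O(r)$. In particular $W(h,g) \ll r/|hg|$.

Let $T_\rho(a)$ be the sum of the terms of \eqref{fourier} with a given ratio $\rho$, which necessarily lies in $\F$. If $\rho = g/h$ in lowest terms and $z = \gcd(ah - g, Q)$, these terms are indexed by $\pm(\ell h, \ell g)$ with $\ell \geq 1$ and $r \mid \ell z$. We have
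\begin{equation}\label{ell}
\sum_{\ell \geq 1,\ r \mid \ell z} \frac{r}{\ell^2} \ll \frac{\gcd(r,z)^2}{r} \leq z,
\end{equation}
so $T_\rho(a) \ll \lambda(a,\rho)$. Define
\[T(a) = \sum_{\rho \in \F} T_\rho(a)\, \one[\lambda(a,\rho) \leq U^4].\]
For $a \in \G$ we have $\Delta(a; P, J) = T(a) + O(1)$. By Lemma~\ref{count}(a) this is $O(R^{C_0} U^4)$, which proves (b).

To prove (c), it is enough to show that
\begin{equation}\label{two}
\E\big( |T(a)|\, \one[a \notin \G] \big) \ll 1 \qquad \text{and} \qquad \E\, T(a) \ll 1.
\end{equation}
For the first estimate, the fractions with $\lambda(a,\rho) \leq U^3$ contribute $O(R^{C_0} U^3 \cdot R^{C_0} U^{-4})$, by parts (a) and (b) of Lemma~\ref{count}. If $a \notin \G$, then a fraction with $U^3 < \lambda(a,\rho) \leq U^4$ is accompanied by a different fraction with $\lambda(a,\rho') > U^4$. So by part (c) of the lemma, these fractions contribute $O(U^4 \cdot R^{C_0} U^{-5})$. Here we may take $C_0$ to be twice a valid exponent, so that the factor $R^{C_0} \cdot R^{C_0}$ in the first bound is replaced by $R^{C_0}$. Both contributions are then $O(R^{C_0}/U) = O(1)$.

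For the second estimate, we sort the terms by $z = \gcd(ah-g, Q)$ and use the identity
\[\one[\gcd(ah - g, Q) = z] = \sum_{f \mid Q/z} \mu(f)\, \one[zf \mid ah - g],\]
which has $O(1)$ nonzero coefficients. This gives
\begin{equation}\label{mean}
\E\, T(a) = \sum_{z \mid Q}\ \sum_{f \mid Q/z} \mu(f) \sum_{\ell \geq 1,\ r \mid \ell z} \Sigma(z, f, \ell),
\end{equation}
where, writing $z_1 = zf$ and allowing both signs of $h$,
\[\Sigma(z,f,\ell) = \sum_{\substack{\gcd(h,\, g z_1) = 1 \\ |hg| \geq z/U^4}} W(\ell h, \ell g)\ \E\big( \one[z_1 \mid ah - g]\, e(a \ell h m_0/Q) \big).\]
We were free to add the condition $\gcd(h, z_1) = 1$, since it follows from $\gcd(h,g) = 1$ and $z_1 \mid ah - g$.

For $0 \leq k < z_1$, let $\theta_k = k/z_1 + \ell m_0/Q$, and let $d_k$ be the denominator of $b\theta_k$. Since $a$ is $u$ plus $b$ times a uniformly random letter, the expectation above equals
\[\frac{1}{z_1} \sum_{0 \leq k < z_1} e(-kg/z_1)\, e(uh\theta_k)\, \one[d_k \mid h].\]
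Only those $k$ with $\gcd(d_k, z_1) = 1$ contribute. If $k$ and $k'$ are two of them, then the denominator of $b(k - k')/z_1$ both divides $z_1$ and is coprime to $z_1$, so it is 1. Hence there are at most $b$ of them.

Using \eqref{basic}, we see that $\Sigma(z,f,\ell)$ is a linear combination, with coefficients of total size $O(r/(z\ell^2))$, of sums as in Lemma~\ref{cross} with the extra conditions $\gcd(h, gz_1) = 1$ and $d_k \mid h$. These sums are still $O(1)$. To see this, write
\[\one[\gcd(h, gz_1) = 1] = \sum_{d \mid h,\ d \mid g} \mu(d) \sum_{d' \mid h,\ d' \mid z_1} \mu(d'),\]
where there are $O(1)$ squarefree values of $d'$. For fixed $d$ and $d'$, substitute $h = \lcm(d, d', d_k)\, h_1$ and $g = d g_1$. Lemma~\ref{cross} then gives the bound $O(1/d^2)$, which is summable.

Finally, by \eqref{ell} and \eqref{mean},
\[\E\, T(a) \ll \sum_{z \mid Q} \frac{\gcd(r,z)^2}{rz} = \sum_{z \mid Q} \frac{\gcd(r,z)}{\lcm(r,z)}.\]
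The last sum is a product over the primes dividing $b$, and each factor is at most $\sum_{k \in \Z} 2^{-|k|} = 3$. This proves \eqref{two}, and hence (c).
\end{proof}

\section{A word of small discrepancy without backtracking}
\label{greedy}

We now fix the parameters. Let $A = 2C_1 + 2$ and $M = A + 2$, and let $K$ be a sufficiently large power of 2. Put $R = \lfloor K^{1/A} \rfloor$, and let $p$ be the least power of 2 with $p \geq 2MK$. Then $p \ll K$, and
\begin{equation}\label{params}
R^{C_1+1} \leq \sqrt{K}, \qquad K R^{1-M} \leq 1/4.
\end{equation}

\begin{definition}
Given a Pascal list $v_0, \ldots, v_{j-1}$ with $j < K$, a block $v_j$ is \emph{admissible} if it extends the list and all of its multipliers lie in $\G$.
\end{definition}

The algorithm keeps track of a potential, in the manner of the method of pessimistic estimators \cite{Raghavan}:

\begin{enumerate}
	\item
		Begin with the empty list.
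	\item
		For $j = 0, 1, \ldots, K-1$, let $v_j$ be the lexicographically least of the admissible blocks that minimize
		\[\Phi_{j+1} = \sum_\sigma\ \prod_{l=0}^{j} 2^{\lfloor |E_l(\sigma)|/K \rfloor}.\]
	\item
		Output the word $W_K$ of the resulting list.
\end{enumerate}

We first show that the algorithm always has a choice, whatever it has chosen before. For a given list of length $j$, let $\G_i$ be the set of letters of $\G$ congruent to $(\partial_j \pi_j)[i]$ modulo $b$. By the \emph{product distribution} we mean the uniform distribution on $\G_0 \times \cdots \times \G_{p-1}$.

\begin{lemma}\label{free}
Every Pascal list of length $j < K$ has an admissible extension. Moreover, let $v_j$ be a uniformly random admissible block, and let $I$ be a set of positions contained in an arc of length $p/2$. Then every event that concerns the multipliers at positions in $I$ has probability at most 3 times its probability under the product distribution.
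\end{lemma}

\begin{proof}
Let $\Omega = b\Z_Q$ and $\Hc = \partial_j(\Omega^p)$. By Lemma~\ref{window}, every element of $\Omega^p$ is uniquely the sum of an element of $bV_j$ and an element of $\Omega^p$ that vanishes at positions $0, \ldots, j-1$. So $\partial_j$ maps the blocks that extend the list bijectively onto $\partial_j \pi_j + \Hc$. It follows that the multipliers of a random admissible block have the product distribution, conditioned on this coset, provided that the coset has positive probability.

Let $a$ have the product distribution. For a character $\chi$ of $\Omega$, let $m_i(\chi)$ be the expectation of $\chi(a[i] - (\partial_j \pi_j)[i])$. Suppose $\G_i$ omits a proportion $\delta$ of its residue class, so that $\delta \leq 1/(2R)$. Then $|m_i(\chi)| \leq \delta/(1-\delta) \leq 1/R$ for $\chi \neq 1$, and $\sum_{\chi \neq 1} |m_i(\chi)|^2 = \delta/(1-\delta)$ by Parseval's identity. Thus
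\begin{equation}\label{parseval}
\sum_{\chi \neq 1} |m_i(\chi)|^M \leq R^{1-M}.
\end{equation}

Let $\Hc^\perp$ be the group of characters $\chi = (\chi_0, \ldots, \chi_{p-1})$ of $\Omega^p$ that are trivial on $\Hc$. Since $y[i+j]$ has coefficient 1 in $(\partial_j y)[i]$, we can prescribe any $p - j$ consecutive letters of $\partial_j y$ and solve for $y \in \Omega^p$ letter by letter. So an element of $\Hc^\perp$ that is trivial at $j$ consecutive positions is trivial. In other words, restricting $\Hc^\perp$ to any $j$ consecutive positions is injective.

Condition on any possible values of $a[i]$ for $i \in I$. By Fourier inversion, the probability that $a \in \partial_j \pi_j + \Hc$ is $(1 + \eta)/|\Hc^\perp|$, where
\[|\eta| \leq \sum_{1 \neq \chi \in \Hc^\perp}\ \prod_{i \notin I} |m_i(\chi_i)|.\]
Since $p/2 \geq MK$, the complement of $I$ contains $M$ disjoint arcs of length $j$. Discard the factors outside these arcs and apply H\"older's inequality. By injectivity, \eqref{parseval} and \eqref{params},
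\[|\eta| \leq (1 + R^{1-M})^j - 1 \leq e^{1/4} - 1 < 1/2.\]
So the probability of the coset, with or without the conditioning, lies between $1/2$ and $3/2$ times $1/|\Hc^\perp|$. The first claim follows at once, and the second follows from Bayes' rule.
\end{proof}

\begin{lemma}\label{moment}
Fix a Pascal list of length $j < K$ and a test $\sigma$, and let $v_j$ be a uniformly random admissible block. Then
\[\E \exp(|E_j(\sigma)|/K) \leq \exp(O(R)).\]
\end{lemma}

\begin{proof}
Let $\sigma = (x, n, \Gamma)$ and $a = \partial_j v_j$. We begin by computing the term of $E_j(\sigma)$ for one place $(i,s)$. Put $q = b^{R-s}$, and write
\[\Gamma_{j+1} = Q\Gamma_j + b^s \alpha + \beta, \qquad 0 \leq \alpha < q, \quad 0 \leq \beta < b^s.\]
By Lemma~\ref{once}, the coset $x - mv_j + V_j$ contains exactly $\Gamma_j$ blocks with $w_j(y) < \Gamma_j$, and exactly one block $y_m$ with $w_j(y_m) = \Gamma_j$. The remaining $R$ digits of $w_{j+1}(y_m)$ are those of
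\[\alpha_m = \hat y_m[i+j] \bmod q \qquad \text{and} \qquad \beta_m = \lfloor \hat y_m[i+j+1]/q \rfloor.\]
Hence, with $m$ ranging over $1, \ldots, n_j$, the term that we want is
\begin{equation}\label{split}
\Big( \#\{m : \alpha_m < \alpha\} - \frac{n_j \alpha}{q} \Big) + \Big( \#\{m : \alpha_m = \alpha,\ \beta_m < \beta\} - \frac{n_j \beta}{Q} \Big).
\end{equation}

We have $\partial_j y_m = \partial_j x - ma$. The condition $w_j(y_m) = \Gamma_j$ fixes $y_m[i], \ldots, y_m[i+j-1]$ modulo $q$. By \eqref{carry} it also fixes $\hat y_m[i+j] - y_m[i+j]$. Therefore
\[\alpha_m \equiv c - m\,a[i] \pmod q,\]
where $c$ depends on neither $m$ nor $v_j$. A run of $q$ consecutive values of $m$ makes no net contribution to the first part of \eqref{split}. Removing such runs and multiplying the congruence by $b^s$, we see that this part equals $\Delta(a[i]; P, J)$, where $P$ is a progression with difference $b^s$ and $J$ is an arc of length $b^s \alpha$. Neither $P$ nor $J$ depends on $v_j$.

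The values of $m$ with $\alpha_m = \alpha$ form a progression $P'$ with difference $q$ and $n_j/q + O(1)$ terms, which depends on $v_j$ only through $a[i]$. For these $m$, the whole of $\hat y_m[i+1 \ldots i+j]$ is fixed by $\Gamma$. So by \eqref{carry},
\[\hat y_m[i+j+1] = c' - m\,a[i+1],\]
where $c'$ does not depend on $m$. If $i \leq p-2$, then $i+j+1-p < j$, and $c'$ does not depend on $v_j$ either. The condition $\beta_m < \beta$ says that this letter is less than $q\beta$. So the second part of \eqref{split} equals $\Delta(a[i+1]; P', J') + O(1)$, where $J'$ is an arc of length $q\beta$ determined by $c'$.

Let $X_i$ be the sum over $s$ of $\Delta(a[i]; P, J) + \Delta(a[i+1]; P', J')$. By Theorem~\ref{good}(b) and \eqref{params}, we have $|X_i| \leq 2R^{C_1+1} \leq 2\sqrt{K}$. Absorbing $X_{p-1}$ into the error term, we get
\[E_j(\sigma) = \sum_{i=0}^{p-2} X_i + O(pR).\]
For $i \leq p-2$, the quantity $X_i$ is a function of $a[i]$ and $a[i+1]$ alone. Its mean under the product distribution is $O(R)$. This follows from Theorem~\ref{good}(c), applied directly to the terms $\Delta(a[i]; P, J)$, and applied after conditioning on $a[i]$ to the terms $\Delta(a[i+1]; P', J')$.

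Divide the indices $0, \ldots, p-2$ into eight classes, according to their parity and the quarter of $[0,p)$ in which they lie. Let $X$ be the sum of the $X_i$ over one class. It involves only multipliers from an arc of length $p/4 + 1$, and its terms are independent under the product distribution. Hoeffding's lemma \cite{Hoeffding} states that $\E\, e^{\theta Y} \leq \exp(\theta\, \E Y + \theta^2 B^2/2)$ for real $\theta$ whenever $|Y| \leq B$. Combining this with Lemma~\ref{free}, we obtain
\[\E \exp(\pm 8X/K) \leq 3 \exp\big( O(pR/K) + O(p/K) \big) = \exp(O(R)).\]
H\"older's inequality over the eight classes now gives $\E \exp(\pm E_j(\sigma)/K) \leq \exp(O(R))$, and the result follows by adding the two estimates.
\end{proof}

\begin{theorem}\label{stage}
The algorithm runs to completion. If the base-$b$ expansion of $\xi \in [0,1)$ begins with $W_K$, then $N D_N(\xi) = O(K^2 R)$ for $1 \leq N \leq |W_K|$.
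\end{theorem}

\begin{proof}
The first statement follows from Lemma~\ref{free}. Let $\Phi_0 = Q^{p+2K} = \exp(O(KR))$ be the number of tests. The errors $E_0, \ldots, E_{j-1}$ do not depend on $v_j$. So by Lemma~\ref{moment}, the average of $\Phi_{j+1}$ over the admissible blocks $v_j$ is at most $\exp(O(R))\, \Phi_j$, and the same bound holds for the minimum. Hence $\Phi_K \leq \exp(O(KR))$. Every term of $\Phi_K$ obeys this bound, so for every test $\sigma$,
\[\sum_{j<K} |E_j(\sigma)| \leq K(K + \log_2 \Phi_K) \ll K^2 R.\]
Now apply Lemma~\ref{errors}.
\end{proof}

Our main result follows by putting these words end to end.

\begin{corollary}\label{main}
For every integer $b \geq 2$ there are a constant $c > 0$ and a computable real number $\xi$, normal in base $b$, such that
\[D_N(\xi) = O\left( \frac{(\log N)^{2-c}}{N} \right) \qquad (N \geq 2).\]
\end{corollary}

\begin{proof}
Let $K_0$ be a sufficiently large power of 2, and let $\xi$ have the base-$b$ expansion
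\[0.\, W_{K_0} W_{2K_0} W_{4K_0} \cdots.\]
Each $W_K$ begins with a zero, so this expansion does not end in $(b-1)^\omega$. The set $\G$ and the integers $\Phi_j$ are found by finite computations, so $\xi$ is computable.

Suppose the $N$th digit lies in $W_K$, with $K > K_0$. Apply Theorem~\ref{stage} to each of the numbers $\{b^t \xi\}$ whose expansion starts at one of $W_{K_0}, \ldots, W_K$. The bounds grow at least geometrically, so their sum gives $N D_N(\xi) \ll K^2 R$. Since $N \geq |W_{K/2}|$, we have $\log N \gg KR$. Let $c = 1/(A+1)$. From $K \ll R^A$ we get $(KR)^c \ll R$, and so
\[K^2 R = \frac{(KR)^2}{R} \ll (KR)^{2-c} \ll (\log N)^{2-c}.\]
In particular $D_N(\xi) \to 0$, so $\xi$ is normal.
\end{proof}

\begin{remark}
Constructing $W_K$ takes $Q^{O(K)}$ steps, since this bounds the number of blocks, the number of tests, and the cost of computing $\G$. As $\log N \gg KR$, the first $N$ digits of $\xi$ can be computed in time polynomial in $N$.
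\end{remark}

\section{Further questions}

Corollary~\ref{main} shows that $(\log N)^2/N$ is not the answer to Korobov's problem, but it does not say what the answer is. Schmidt's bound remains the best lower bound that we know. Is there a normal number with $N D_N(\xi) = O(\log N)$, or does the relation between consecutive points $\{b^t \xi\}$ force a larger discrepancy?

We have made no effort to optimize $c$. It is small mainly because of the divisor estimates in Lemma~\ref{count}, and it depends on $b$ through the number of divisors of $Q$. It would be interesting to know how far the method can be pushed, and in particular whether the exponent $2 - c$ can be replaced by $3/2$.

Finally, the morphisms $\varphi_j$ are specified by a search. Both for Levin's number and for the greedy words of \cite{GPS}, the $N$th symbol can be found in time polynomial in $\log N$. Is there a number with this property and with discrepancy $o((\log N)^2/N)$?

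\end{document}
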